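\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\bu}{\mathbf u}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[Universality of vortex sheet dynamics]{Universality of vortex sheet dynamics for the 2D Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an ideal fluid on the flat two-dimensional torus, or in a bounded simply connected planar domain which has a rotational symmetry and is not a disc. We prove that every mechanical system on a Riemannian manifold of any dimension is, on bounded parts of its phase space and after an arbitrarily small perturbation, the restriction of the unforced Euler equation to a finite-dimensional invariant manifold. This manifold consists of flows with finitely many nearly circular vortex sheets, each enclosing constant vorticity. In particular, the Euler equation in one fixed two-dimensional domain contains, up to orbit equivalence, every geodesic flow of negative curvature and the suspension of every hyperbolic set. The proof combines a center manifold reduction with a sequence of normally hyperbolic limits.
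\end{abstract}

\maketitle
{\small{\bf Keywords:} Euler equation, vortex sheets, universality, center manifold, Anosov flows.}

\section{Introduction}
Let $\Omega$ be a bounded simply connected domain in $\R^2$, or the torus $\T^2=\R^2/(2\pi\mathbb Z)^2$. The velocity $\bu$ and pressure $P$ of an ideal fluid in $\Omega$ obey the Euler equation
\begin{equation}\label{1-1}
\begin{cases}
\partial_t\bu+\bu\cdot\nabla\bu=-\nabla P&\text{in }\Omega,\\
\nabla\cdot\bu=0&\text{in }\Omega,\\
\bu\cdot\mathbf n=0&\text{on }\partial\Omega.
\end{cases}
\end{equation}
We write $\bu=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi)$, so that the vorticity is $\omega=-\Delta\psi$. In a bounded domain,
\[
\psi(x)=\int G(x,y)\,d\omega(y),\qquad G(x,y)=\frac1{2\pi}\ln\frac1{|x-y|}-H(x,y),
\]
where $G$ is the Dirichlet Green function. The energy is $\mathcal E(\bu)=\frac12\int_\Omega|\bu|^2$. A weak solution is a continuous curve of such fields in $L^2$ with $\iint(\bu\cdot\partial_t\phi+\bu\otimes\bu:\nabla\phi)=0$ for all smooth, compactly supported, divergence-free $\phi$.

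A vortex sheet is a curve across which the tangential velocity jumps. We denote by $\mathcal S^r$ the set of velocity fields whose vorticity is a finite sum
\[
\omega=\sum_j\big(\varpi_j\mathbf 1_{D_j}+\gamma_j\delta_{\Gamma_j}\big),\qquad \Gamma_j=\partial D_j.
\]
Here the $D_j$ are convex $C^r$ domains with disjoint closures in $\Omega$, the $\varpi_j$ are constants, and $\gamma_j\in C^r(\Gamma_j)$.

Global weak solutions for vortex sheet data of one sign were obtained by Delort \cite{Del}. The evolution of the sheet itself is ill-posed in Sobolev spaces \cite{CO}, because it is elliptic in space and time \cite{DR,Leb,Wu}. Solutions which remain regular sheets for all time are therefore of special interest. Relative equilibria in the plane were studied by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY1,GPSY2}. Cao, Qin and Zou \cite{CQZ} constructed stationary sheets in domains by perturbing small circles placed at nondegenerate critical points of the Kirchhoff--Routh function. Their work is our starting point. We ask what small circular sheets can do when they are allowed to move.

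This is an instance of a general question: which finite-dimensional dynamics occur in the phase space of the Euler equation? Arnold \cite{Arn} interpreted \eqref{1-1} as a geodesic flow and compared it with geodesic flows of negative curvature. Tao \cite{Tao2} embedded every conservative homogeneous quadratic ODE in the Euler equation of some closed Riemannian manifold. Torres de Lizaur \cite{TdL} deduced that every flow on a closed manifold embeds after a small perturbation, and so obtained Anosov flows and horseshoes. In these theorems the fluid fills a manifold of high dimension whose metric depends on the dynamics. The chaotic example of \cite{TdL} has dimension $21$.

In physical dimensions, the universality theorems of \cite{BFP,CMPP} concern the particle paths of steady three-dimensional flows, so the velocity field does not evolve. The recent preprint \cite{NS} obtains chaos for the forced Navier--Stokes equations. For the unforced two-dimensional Euler equation, invariant tori carrying quasi-periodic motion were constructed in \cite{BHM,CF,EPT}.

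\emph{We prove a universality theorem for the time-dependent Euler equation in dimension two, with the Euclidean metric and in a domain that does not depend on the dynamics.}

By a \emph{mechanical system} we mean a smooth Riemannian manifold $M$ together with a potential $V\in C^\infty(M)$. Newton's equation $\nabla_{\dot q}\dot q=-\nabla V(q)$ defines a vector field $X$ on $TM$, which conserves $E=\frac12|\dot q|^2+V(q)$. Our main result is the following.

\begin{theorem}\label{thm1}
Let $\Omega$ be either $\T^2$, or a bounded simply connected domain containing the origin which is invariant under the rotation by $2\pi/m$ for some $m\ge2$ and is not a disc. Let $(M,V)$ be a mechanical system, $O\subset TM$ a relatively compact open set, $r\ge3$ and $\delta>0$. Then there are a $C^r$ vector field $Y$ on $O$ and a map $\Phi:O\to\mathcal S^r$, which is a homeomorphism onto its image in $L^2(\Omega)$, such that:
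\begin{itemize}
\item[(i)] $\|Y-X\|_{C^r(O)}<\delta$.
\item[(ii)] For every integral curve $p(t)$ of $Y$, $\bu(t)=\Phi(p(t))$ is a weak solution of \eqref{1-1} with constant energy.
\item[(iii)] $\|c_1\,\mathcal E\circ\Phi+c_2-E\|_{C^r(O)}<\delta$ for some constants $c_1>0$ and $c_2$.
\end{itemize}
\end{theorem}

\begin{remark}
Rectangles, regular polygons and noncircular ellipses are admissible. Symmetry keeps one strong vortex at the origin, and the deviation of $\Omega$ from a disc removes a neutral rotation. We make no claim for the disc or for domains without symmetry.
\end{remark}

\begin{remark}
The solutions are exact and piecewise classical. Unlike those of \cite{TdL} they are not smooth, and the systems realized are conservative. Since the Cauchy problem for sheets is ill-posed, invariance of $\Phi(O)$ is meant in the sense of (ii). No stability is asserted. Zeros of $Y$, for instance those near nondegenerate critical points of $V$, give stationary vortex sheets.
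\end{remark}

For structurally stable dynamics the perturbation has no effect up to orbit equivalence. We say that \eqref{1-1} \emph{contains} a flow on a compact space if an orbit equivalent flow admits an embedding into $\mathcal S^r\subset L^2(\Omega)$ which maps its trajectories to global weak solutions with constant energy.

\begin{corollary}\label{cor}
In every $\Omega$ as in Theorem \ref{thm1}, the Euler equation contains
\begin{itemize}
\item[(i)] the geodesic flow on the unit tangent bundle of every closed manifold of negative curvature;
\item[(ii)] the suspension of every compact hyperbolic set of every smooth diffeomorphism of a closed manifold.
\end{itemize}
\end{corollary}

We now outline the proof. A rigidly rotating disc of fluid, surrounded by fluid at rest, is a stationary vortex sheet wherever it is placed. All its shape modes are hyperbolic, so near several such discs the Euler equation has a finite-dimensional center manifold. On this manifold the discs move approximately like solid bodies with circulation.

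The main difficulty is that a body with circulation normally gyrates rapidly, and invariant manifolds need not persist in the presence of such elliptic directions. We avoid them in three steps.

First, a central vortex is fixed by symmetry. The other circulations are tuned so that each disc has a circle of equilibria, with hyperbolic transverse motion. The discs then move like beads on concentric wires.

Second, a chain of beads along a logarithmic spiral of a particular pitch is a hyperbolic equilibrium. Its weights can be chosen to create any polynomial field near the origin.

Third, light beads in this field form a network of oscillators. We arrange that its quadratic potential is nonpositive with a large kernel, on which any polynomial potential can be produced. Nash's embedding theorem then gives all mechanical systems.

Several tools come from earlier work. Extending the sheet equations through zero radius follows \cite{CQZ}. Center manifolds for elliptic problems are due to Kirchg\"assner \cite{Kir} and Mielke \cite{Mie}. The instability of circular vortices with sheets is classical \cite{MT}. For bodies with circulation and their small-size limits, see \cite{GLMS,GS}. Realizing prescribed dynamics on invariant manifolds is a method from parabolic equations \cite{Pol}. Normal hyperbolicity is used for a similar purpose in \cite{TdL}, and Nash's theorem in \cite{Tao1}. The transversality argument in Lemma \ref{l6-4} is in the spirit of \cite{CdV}.

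Section \ref{s2} contains the sheet equations and a lemma on singular limits. In Sections \ref{s3} and \ref{s4} we prove smoothness, compute the linearization and construct the center manifold. Section \ref{s5} derives the disc and bead systems. Section \ref{s6} constructs the potentials, and Section \ref{s7} proves Theorem \ref{thm1} and Corollary \ref{cor}.

\section{Formulation and functional setting}\label{s2}
The integer $r\ge3$ is fixed throughout. The torus is treated at the end, and until then $\Omega$ is a bounded domain. We identify $\R^2$ with $\C$ and put $a\cdot b=\Re(\bar ab)$ and $a\times b=\Im(\bar ab)$. The complex velocity is $\bar\bu=2i\partial_z\psi$.

The function $H(\cdot,0)$ is harmonic and invariant under the rotation by $2\pi/m$. It is not constant, because $G(\cdot,0)$ vanishes on $\partial\Omega$ and $\Omega$ is not a disc. After rotating $\Omega$ we therefore have
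\begin{equation}\label{2-1}
2\pi\big(H(0,0)-H(z,0)\big)=c_0\Re z^{m\ell}+O(|z|^{m\ell+1}),\qquad c_0>0,\quad \ell\ge1.
\end{equation}
If $\bu$ is a solution, so is $c\,\bu(x,ct)$ for $c>0$. Also, a solution $\bu$ in $\lambda^{-1}\Omega$ gives the solution $\lambda\bu(x/\lambda,t)$ in $\Omega$. We work in $\lambda^{-1}\Omega$ with $\lambda$ small. Up to an additive constant, its Green function is
\[
G_\lambda(x,y)=\frac1{2\pi}\ln\frac1{|x-y|}-H_\lambda(x,y),\qquad H_\lambda(x,y)=H(\lambda x,\lambda y)-H(0,0).
\]
For fixed total circulation, $\mathcal E=\frac12\iint G_\lambda\,d\omega\,d\omega+\text{const}$.

Fix $a_0=1$ and $a_1,\dots,a_N>0$, and put $\rho_j=\ep a_j$. Let $\mathcal B=B_1\times\dots\times B_N$, where the $B_j\subset\C$ are bounded open sets such that the $mN$ sets $e^{2\pi in/m}\overline{B_j}$ are disjoint and avoid $0$. We place one vortex at $x_0=0$, one at each $x_j\in B_j$, and the rotated copies of the latter. All configurations are invariant under the rotation by $2\pi/m$. A sum without indicated range runs over all $mN+1$ vortices in Sections \ref{s2}--\ref{s5}.

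The $j$th vortex has boundary and vorticity
\begin{gather*}
z_j(\theta)=x_j+\rho_jZ_j(\theta),\qquad Z_j=(1+2\eta_j)^{1/2}e^{i\theta},\\
\omega_j=2\cdot\mathbf 1_{D_j}+(z_j)_\#\big(\rho_j^2\gamma_j\,d\theta\big).
\end{gather*}
The complex velocity induced on it by the other vortices and by the wall is
\begin{equation}\label{2-2}
f_j(z)=\sum_l\int K_{jl}(z,y)\,d\omega_l(y),\qquad
K_{jl}=\begin{cases}2i\partial_zG_\lambda,&l\ne j,\\-2i\partial_zH_\lambda,&l=j.\end{cases}
\end{equation}
Near $(x_j,x_l)$ the kernel $K_{jl}$ is holomorphic in $z$ and harmonic in $y$. By the formulas of Plemelj and Green, the average of the velocities on the two sides of $\Gamma_j$ is $\rho_jU_j$, where
\begin{equation}\label{2-3}
\begin{split}
\overline{U_j(\theta)}={}&\frac1{2\pi i}P.V.\!\int_0^{2\pi}\frac{\gamma_j(\alpha)\,d\alpha}{Z_j(\theta)-Z_j(\alpha)}\\
&+\frac1{2\pi}\int_0^{2\pi}\frac{\overline{Z_j(\theta)-Z_j(\alpha)}}{Z_j(\theta)-Z_j(\alpha)}Z_j'(\alpha)\,d\alpha+\frac{f_j(z_j(\theta))}{\rho_j}.
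\end{split}
\end{equation}
The equations of motion are
\begin{equation}\label{2-4}
\begin{gathered}
\dot x_j=\rho_jc_j,\qquad \partial_t\eta_j=(U_j-c_j)\times Z_j',\\
\partial_t\gamma_j=-\partial_\theta\Big(\gamma_j\frac{(U_j-c_j-\partial_tZ_j)\cdot Z_j'}{|Z_j'|^2}\Big).
\end{gathered}
\end{equation}
We require that $\eta_j$ have no Fourier modes $0,\pm1$. The mean of $\partial_t\eta_j$ vanishes by incompressibility. The vanishing of its modes $\pm1$ determines $c_j\in\C$ for small $\eta_j$, since $c\times Z_j'=c\cdot e^{i\theta}$ when $\eta_j=0$. Symmetry gives $c_0=0$. In terms of the outer and inner velocities $\bu^\pm$, the last equation reads
\begin{equation}\label{2-5}
\rho_j^2\,\partial_t\gamma_j=-\tfrac12\partial_\theta\big(|\bu^+-\partial_tz_j|^2-|\bu^--\partial_tz_j|^2\big).
\end{equation}

Write $\gamma_j=-1+b_j+p_j\cdot e^{i\theta}+g_j$, where $g_j$ has only modes $|n|\ge2$. The numbers $b_j$ are conserved and are treated as parameters, and $p_0=0$. Let $X^k$ be the space of
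\[
h=(\eta_j,g_j)_{j=0}^N\in(H^{k+1}\times H^k)^{N+1}
\]
with only modes $|n|\ge2$ and with $\eta_0,g_0$ of period $2\pi/m$. We take $k=r+1$ and write \eqref{2-4} as
\begin{equation}\label{2-6}
\frac d{dt}(x,p,h)=\mathcal F(\ep,\lambda,b;x,p,h),\qquad (x,p,h)\in\mathcal B\times\C^N\times X^k.
\end{equation}
When $b,p,h$ vanish, $\omega_j$ is a radial measure $\omega_j^0$ of total mass zero. It annihilates harmonic functions, and its Newtonian potential vanishes outside $D_j$. Hence $\mathcal F(\ep,\lambda,0;x,0,0)=0$ for all $x$.

\begin{lemma}\label{l2-1}
Let $\ep,\lambda>0$ be small. A $C^1$ solution of \eqref{2-6} with small $h$ defines a weak solution in $\mathcal S^r$ with constant energy, and
\begin{equation}\label{2-7}
\frac d{dt}\int z\,d\omega_j=\int\overline{f_j}\,d\omega_j .
\end{equation}
\end{lemma}
\begin{proof}
The curves are convex because they are $C^2$-close to circles. The velocity is $C^1$ up to $\Gamma_j$ from each side. Let $\tilde\bu$ equal $\bu$ off the sheets and $\frac12(\bu^++\bu^-)$ on them. Since $\partial_tZ_j\times Z_j'=\partial_t\eta_j$, the second equation in \eqref{2-4} says that $\Gamma_j$ moves with the normal velocity of the fluid. The third says that the sheet measure is transported along $\Gamma_j$ by $\tilde\bu$. Thus $\omega_j$ is transported by $\tilde\bu$, and $\partial_t\omega+\nabla\cdot(\tilde\bu\,\omega)=0$.

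Continuity of the normal velocity gives $\nabla\cdot(\bu\otimes\bu-\frac12|\bu|^2I)=i\tilde\bu\,\omega$ in distributions. Hence the curl of $\partial_t\bu+\nabla\cdot(\bu\otimes\bu)$ vanishes, which is the weak formulation.

Differentiating along the transport, we obtain
\[
\frac{d\mathcal E}{dt}=\frac12\iint\big(\nabla_xG_\lambda\cdot\tilde\bu(x)+\nabla_yG_\lambda\cdot\tilde\bu(y)\big)\,d\omega\,d\omega=\int\tilde\bu\cdot P.V.\nabla\psi\,d\omega=0 .
\]
The double integral converges absolutely. Its integrand is bounded on $\Gamma_j\times\Gamma_j$, since $\tilde\bu$ is Lipschitz along $\Gamma_j$, and is $O(|x-y|^{-1})$ elsewhere. Finally, $\frac d{dt}\int z\,d\omega_j=\int\tilde\bu\,d\omega_j$. The self-induced velocity contributes nothing to this integral because its kernel is odd.
\end{proof}

We shall pass to several successive limits, using the following notion. A triple $(P,X,E)$ consisting of a smooth manifold, a smooth vector field and a smooth function is \emph{realizable} if, for every relatively compact open $O\subset P$ and every $\delta>0$, there are a $C^r$ field $Y$ on $O$ and a continuous injection $\Phi:O\to\mathcal S^r$ satisfying (i)--(iii) of Theorem \ref{thm1}. By first enlarging $O$, we can make $\Phi$ a homeomorphism onto its image.

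Realizability is preserved by diffeomorphisms, by restriction to open sets, by multiplying $X$ or $E$ by positive constants, and by adding a constant to $E$. It implies $XE=0$.

\begin{lemma}\label{l2-2}
Let $\pi:\mathcal N\to P$ be a vector bundle and $A$ a smooth endomorphism of $\mathcal N$ with no eigenvalue on the imaginary axis. Let $\mathcal A$ be the vertical vector field $\dot p=0$, $\dot y=A(p)y$. Let $(\mathcal N_n,X_n,E_n)$ be realizable, where the open sets $\mathcal N_n\subset\mathcal N$ eventually contain each compact set. Suppose that $\mu_n\to0^+$ and that, in $C^\infty_{loc}$,
\[
\mu_nX_n\to\mathcal A,\qquad d\pi(X_n)\to F,\qquad E_n\to E .
\]
Then $(P,F|_{y=0},E|_{y=0})$ is realizable. In particular, taking rank zero, $C^\infty_{loc}$ limits of realizable systems are realizable.
\end{lemma}
\begin{proof}
We use the persistence theorem of \cite{Fen} and \cite[Theorem 4.1]{HPS}: if a closed manifold is $r$-normally hyperbolic for a flow, then every $C^r$-close vector field has a $C^r$-close invariant manifold. A closed manifold of equilibria with hyperbolic normal linearization is $r$-normally hyperbolic.

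Given $O$, choose a compact smooth domain $P'\subset P$ whose interior contains $\overline O$. Let $(Y_n,\Phi_n)$ realize $(X_n,E_n)$ with error $1/n$ on a fixed neighborhood of the zero section over $P'$. Extend $\mathcal N$ and $A$ to the double of $P'$, by pulling back under a smooth map to $P'$ which is the identity near $\overline O$.

Let $\chi$ be a cutoff with small support, equal to $1$ near the zero section over $\overline O$. Then $\mathcal A+\chi(\mu_nY_n-\mathcal A)\to\mathcal A$ in $C^r$. These fields therefore have invariant sections $\sigma_n\to0$ in $C^r$. For large $n$, the field $Y_n$ is tangent to $\sigma_n$ over $O$. We take $Y=d\pi(Y_n)\circ\sigma_n$ and $\Phi=\Phi_n\circ\sigma_n$.
\end{proof}

\section{Extension and regularity of functionals}\label{s3}
Equation \eqref{2-6} was derived for $\ep,\lambda>0$. We now continue it through $\ep=\lambda=0$.

\begin{proposition}\label{p3-1}
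For $x$ in a neighborhood of $\overline{\mathcal B}$ and $(\ep,\lambda,b,p,h)$ near zero, $\mathcal F$ extends to a $C^\infty$ map with values in $\C^N\times\C^N\times X^{k-1}$. It has the form
\begin{equation}\label{3-1}
\mathcal F=\mathcal F^0(b;p,h)+\ep\,\mathcal F^1(\ep,\lambda,b;x,p,h),
\end{equation}
where $\mathcal F^0$ and $\mathcal F^1$ are smooth and the $x$-component of $\mathcal F^0$ is zero. Moreover, for fixed $\ep>0$, the self-energy
\[
S(\omega_j)=\frac1{4\pi}\iint\ln\frac1{|z-z'|}\,d\omega_j\,d\omega_j
\]
is a smooth function of $(\eta_j,\gamma_j)$.
\end{proposition}
\begin{proof}
Put
\[
Q_Z(\theta,\alpha)=\frac{Z(\theta)-Z(\alpha)}{e^{i\theta}-e^{i\alpha}}.
\]
For $Z=e^{in\theta}$ this is a sum of $|n|$ distinct monomials $\pm e^{i(a\theta+a'\alpha)}$ with $a+a'=n-1$ and $|a|,|a'|\le|n|$. Hence $Z\mapsto Q_Z$ is bounded from $H^{k+1}(\T)$ to the algebra $H^{k+1/2}(\T^2)$. Since $Q_Z=1$ for $Z=e^{i\theta}$, the map $Z\mapsto1/Q_Z$ is smooth near the circle.

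Next we show that
\begin{equation}\label{3-2}
(K,\phi)\mapsto P.V.\!\int_0^{2\pi}\frac{K(\theta,\alpha)\phi(\alpha)}{e^{i\theta}-e^{i\alpha}}\,d\alpha
\end{equation}
is bounded from $H^{k+1/2}(\T^2)\times H^k$ to $H^k$. With $K=1$ it sends $e^{in\alpha}$ to $\pm\pi e^{i(n-1)\theta}$. The $n$th Fourier coefficient of \eqref{3-2} is thus bounded by
\[
\pi\sum_l\hat K_l\,|\phi_{n+1-l}|,\qquad \hat K_l=\sum_{a+a'=l}|K_{aa'}|.
\]
The Cauchy--Schwarz inequality gives $\sum_l(1+|l|)^{2k}\hat K_l^2\le C\|K\|^2_{H^{k+1/2}}$. The bound follows because $H^k$ is an algebra.

The first two terms of \eqref{2-3} are obtained from \eqref{3-2} with $K=1/Q_{Z_j}$ and $\phi=\gamma_j$, $Z_j'$ or $\overline{Z_j}Z_j'$. They are therefore smooth with values in $H^k$, and they do not depend on $\ep,\lambda,x$. For the third term we use
\begin{equation}\label{3-3}
\int\phi\,d\omega_l=\rho_l^2\int_0^{2\pi}\Big(\phi(x_l+\rho_lZ_l)\gamma_l+2(1+2\eta_l)\int_0^1\phi(x_l+t\rho_lZ_l)\,t\,dt\Big)d\theta .
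\end{equation}
The kernels $K_{jl}$ are smooth in $(z,y,\lambda)$, and $\rho_l^2/\rho_j=\ep a_l^2/a_j$. So the third term is $\ep$ times a smooth map into $H^k$. The remaining operations in \eqref{2-4} are products, quotients, the solution of a $2\times2$ system for $c_j$, and one derivative in the equation for $\gamma_j$. This proves \eqref{3-1}.

Finally, Green's formula turns $S(\omega_j)$ into double integrals over $\Gamma_j$. Their kernels have the form $P_1+P_2\ln|z-z'|$, with $P_1,P_2$ polynomials in the coordinates of $z-z'$. Smoothness follows from $\ln|Z(\theta)-Z(\alpha)|=\ln|e^{i\theta}-e^{i\alpha}|+\ln|Q_Z|$.
\end{proof}

\section{Linearization and center manifold}\label{s4}
\begin{lemma}\label{l4-1}
The derivative of $\mathcal F^0$ with respect to $(p,h)$ at zero is $(p,h)\mapsto(0,0,Lh)$. Here $L:X^k\to X^{k-1}$ is an isomorphism, and
\begin{equation}\label{4-1}
\|(i\sigma-L)^{-1}\|_{X^{k-1}\to X^{k-1}}\le\frac C{1+|\sigma|},\qquad\sigma\in\R .
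\end{equation}
\end{lemma}
\begin{proof}
The map $\mathcal F^0$ describes isolated vortices of radius $1$. By rotation invariance the Fourier modes decouple. In polar coordinates $(R,\theta)$, the unperturbed stream function is $(1-R^2)/2$ inside the circle and $0$ outside.

Let $n\ge2$, and let $\eta,g$ be the amplitudes of the mode $e^{in\theta}$. The perturbation of the stream function is $AR^ne^{in\theta}$ inside and $BR^{-n}e^{in\theta}$ outside. Continuity of $\psi$ and the relation $\gamma=(\bu^+-\bu^-)\cdot Z'$ give
\[
A=B+\eta,\qquad g=n(A+B)-2\eta .
\]
From \eqref{2-4} and \eqref{2-5} we get $\dot\eta=inB$ and $\dot g=in(\eta-nA)$. Eliminating $A$ and $B$,
\[
\frac d{dt}\begin{pmatrix}n\eta\\g\end{pmatrix}=nL_n\begin{pmatrix}n\eta\\g\end{pmatrix},\qquad
L_n=\frac i2\begin{pmatrix}2/n-1&1\\-1&-1\end{pmatrix}.
\]
The eigenvalues of $L_n$ are $-\frac i2(1-n^{-1})\pm\frac12\sqrt{1-n^{-2}}$. The matrices $L_n$, $2\le n\le\infty$, thus form a compact family with no imaginary eigenvalue. Consequently $\|(i\sigma-nL_n)^{-1}\|\le C/(n+|\sigma|)$. Negative modes are complex conjugates, so the assertions on $L$ follow.

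For $n=1$ we have $\eta=0$. The inner perturbation is a uniform flow, and $c$ equals its velocity. Thus $\bu^--\partial_tz$ is unperturbed, and \eqref{2-5} gives $\dot p=0$ to first order.
\end{proof}

We use Mielke's theorem \cite{Mie} in the following form; see also \cite[Theorem 4.1]{BGT}. Consider
\[
\dot\xi=\mathcal R_1(\xi,h;\mu),\qquad \dot h=Lh+\mathcal R_2(\xi,h;\mu),
\]
where $\xi$ and the parameter $\mu$ are finite-dimensional, and $L$ is a closed, densely defined operator on a Hilbert space satisfying \eqref{4-1}. Suppose that $\mathcal R=(\mathcal R_1,\mathcal R_2)$ is $C^{n+2}$ near zero, with $h$ in the domain of $L$. Suppose also that $\mathcal R$ and $\partial_{(\xi,h)}\mathcal R$ vanish at zero. Then near zero there is a $C^n$ map $\mathfrak h(\xi;\mu)$ into the domain of $L$, with $\mathfrak h(0;0)=0$ and $\partial_\xi\mathfrak h(0;0)=0$. Its graph is locally invariant and contains every solution which stays sufficiently small for all $t\in\R$.

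\begin{proposition}\label{p4-2}
For all sufficiently small $\ep,\lambda>0$ there is a $C^{r+3}$ map $\mathfrak h(x,p,b)\in X^k$, defined for all $x\in\mathcal B$ and small $p,b$, whose graph is locally invariant under \eqref{2-6}. It satisfies $\mathfrak h(x,0,0)=0$ and $\|\partial_p\mathfrak h\|\le1$.
\end{proposition}
\begin{proof}
To cover all of $\mathcal B$ with a local theorem, we compress the variable $x$. Multiply $\mathcal F^1$ by a compactly supported cutoff in $x$ which equals $1$ on $\mathcal B$. Put $\ep=\sigma^{r+6}$ and $\hat x=\sigma x$. In the variables $(\hat x,p,h)$, the terms coming from $\ep\mathcal F^1$ have the form
\[
\sigma^{r+6}R(\sigma,\lambda,b;\hat x/\sigma,p,h),
\]
with $R$ smooth and compactly supported in $x$. Their derivatives of order $n\le r+6$ are $O(|\sigma|^{r+6-n})$. Extended by zero to $\sigma=0$, they are of class $C^{r+5}$.

By Lemma \ref{l4-1}, Mielke's theorem applies with $\xi=(\hat x,p)$ and $\mu=(\sigma,\lambda,b)$. For small $\sigma>0$, the set $\sigma\mathcal B$ lies in the neighborhood which it provides. For $b=0$ the equilibria $(\hat x,0,0)$ lie on the graph. The bound on $\partial_p\mathfrak h$ follows by continuity.
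\end{proof}

\section{Reduction to discs and beads}\label{s5}
Fix radii $R_1,\dots,R_N>0$ and put
\[
\nu_j=R_j^{-2},\qquad \kappa_0=2\pi,\qquad \kappa_j=2\pi\rho_j^2\nu_j\quad(j\ne0).
\]
We first describe the potential flow around discs of radii $\rho_j$, centers $x_j$, velocities $v_j$ and circulations $\kappa_j$, where $v_0=0$. Its vorticity consists of measures $\mu_j$ on the circles $z=x_j+\rho_je^{i\theta}$, defined by
\begin{equation}\label{5-1}
\begin{gathered}
\mu_j=\Big(\frac{\kappa_j}{2\pi}+\rho_j\phi_j\Big)d\theta,\qquad
\phi_j=2\Re\Big[\big(f_j(x_j+\rho_je^{i\theta})-\bar v_j\big)ie^{i\theta}\Big],\\
f_j=\sum_l\int K_{jl}(\cdot,y)\,d\mu_l(y).
\end{gathered}
\end{equation}
The functions $\phi_l$ have mean zero, so they contribute $O(\ep^2\|\phi_l\|_\infty)$ to $f_j$. A Neumann series shows that \eqref{5-1} has a unique solution for small $\ep$. It is symmetric, smooth in $(\ep,\lambda,x)$ and affine in $v$.

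Write $f_j=\sum_{n\ge0}f_{j,n}(z-x_j)^n$ and $P_j=v_j-\overline{f_{j,0}}$. Then
\begin{equation}\label{5-2}
\begin{gathered}
\int(z-x_j)\,d\mu_j=2\pi i\rho_j^2P_j,\\
\int(z-x_j)^{n+1}d\mu_j=-2\pi i\rho_j^{2n+2}\,\overline{f_{j,n}}\qquad(n\ge1).
\end{gathered}
\end{equation}
Expanding the Cauchy kernel shows that $\mu_j$ induces the complex velocity $\bar v_j-f_j$ inside its circle. The total velocity there is therefore $v_j$.

Since $\partial_vf_j=O(\ep^2)$, the map $v\mapsto(P_j)_{j=1}^N$ is an affine bijection. We may thus define the \emph{disc system} on $\mathcal B\times\C^N$ by
\begin{equation}\label{5-3}
\dot x_j=v_j,\qquad\frac d{dt}\int z\,d\mu_j=\int\overline{f_j}\,d\mu_j,\qquad
E=\frac12\sum_{j,l}\iint G_\lambda\,d\mu_j\,d\mu_l .
\end{equation}

\begin{proposition}\label{p5-1}
The disc system is realizable for all sufficiently small $\ep,\lambda>0$.
\end{proposition}
\begin{proof}
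We fix $\ep,\lambda$ and let a new parameter $s$ tend to $0^+$, with $(x,v)$ in a compact set. The state with vorticities $\omega_j^0+s\mu_j$ has coordinates
\[
b=s\hat b,\qquad p=s\hat p(x,v),\qquad h=s\hat h(x,v),
\]
and $v\mapsto\hat p$ is an affine bijection by \eqref{5-2}. In this state the velocity is $i(z-x_j)+sv_j$ in $D_j$ and $O(s)$ outside the discs. Hence $\dot x_j=sv_j$, $\partial_t\eta_j=0$ and $|\bu^--\partial_tz_j|=\rho_j$. By \eqref{2-5}, $\partial_t\gamma_j=O(s^2)$.

Let $\mathcal L_p$ and $\mathcal L_h$ be the derivatives of the $p$- and $h$-components of $\mathcal F$ with respect to $(p,h,b)$, at the equilibrium with centers $x$. We have shown that both annihilate $(\hat p,\hat h,\hat b)$.

Now write $\mathfrak h(x,s\hat p,s\hat b)=sh_1+O(s^2)$. On the graph, $\dot h=\partial_x\mathfrak h\,\dot x+\partial_p\mathfrak h\,\dot p$, and the first term is $O(s^2)$. At order $s$ this gives
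\[
(\mathcal L_h-\partial_p\mathfrak h\,\mathcal L_p)(0,h_1-\hat h,0)=0 .
\]
By \eqref{3-1}, Lemma \ref{l4-1} and the bound $\|\partial_p\mathfrak h\|\le1$, the operator acting on $h_1-\hat h$ is $L+O(\ep)$, uniformly for $x\in\mathcal B$. It is invertible, so $h_1=\hat h$.

We use $(x,v)$ as coordinates on the graph, through $p=s\hat p(x,v)$. The point $(x,v)$ differs from the state $\omega_j^0+s\mu_j$ by $O(s^2)$, and only in $h$. Therefore $\dot x=sv+O(s^2)$ and $\dot p=O(s^2)$. Since $\mathfrak h\in C^{r+3}$, Taylor's formula shows that the reduced vector field divided by $s$ converges in $C^r$ to a field $Y_0$ with $\dot x=v$.

To identify $Y_0$, recall that $\omega_j^0$ annihilates harmonic functions. By \eqref{3-3}, if $K$ is harmonic in each variable, then on the graph
\begin{equation}\label{5-4}
\begin{gathered}
\int z\,d\omega_j=s\int z\,d\mu_j+O(s^2),\\
\iint K\,d\omega_j\,d\omega_l=s^2\iint K\,d\mu_j\,d\mu_l+O(s^3),
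\end{gathered}
\end{equation}
in $C^r$ with respect to $(x,v)$. Dividing \eqref{2-7} by $s^2$, we find that $Y_0$ is the field \eqref{5-3}.

The energy consists of terms covered by \eqref{5-4} and of the self-energies. By rotation invariance, the differential of $S$ at $\omega_j^0$ vanishes on all nonzero Fourier modes. Hence
\[
S(\omega_j)=S(\omega_j^0+s\mu_j)+O(s^3)=S(\omega_j^0)+s^2S(\mu_j)+O(s^3).
\]
There is no cross term, because the potential of $\omega_j^0$ vanishes on the circle. Thus $s^{-2}(\mathcal E-\text{const})\to E$ in $C^r$.

The velocity field depends continuously on $(x,v)$. It determines the centroids of the $D_j$ and the numbers $s^{-1}\int z\,d\omega_j$. As a function of $(x,v)$, these data converge in $C^1$ to the diffeomorphism $(x,v)\mapsto(x,\int z\,d\mu_j)$. This gives injectivity for small $s$. Lemma \ref{l2-1} and a rescaling of time complete the proof.
\end{proof}

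Next we let the radii shrink, with $\lambda$ determined by
\[
(1+m\ell)\,c_0\lambda^{m\ell}=\ep^2 .
\]
In the rest of this section, error terms are locally uniform together with all their derivatives in $(x,v)$. Put
\[
V_j(R)=-\nu_j\ln R-\frac1{2R^2},\qquad \mathcal D_j=\nu_j+\frac{x_j}{|x_j|^2}\cdot\nabla_{x_j},\qquad \psi_1(z)=\frac{\Re z^{m\ell}}{1+m\ell}.
\]

\begin{lemma}\label{l5-2}
Up to an additive constant, $E/(2\pi m\ep^2)=\frac12\langle\mathsf M(x)v,v\rangle+\mathcal V(x)$, where
\begin{gather*}
\mathsf M=\diag(a_j^2)+O(\ep^2),\qquad\mathcal V=\sum_{j=1}^Na_j^2V_j(|x_j|)+\ep^2\,\mathcal U(x)+o(\ep^2),\\
\mathcal U=\sum_{j=1}^N\big(a_j^2\mathcal D_j\psi_1(x_j)+\mathcal U_j(|x_j|)\big)-\sum_{1\le j<l\le N}a_j^2a_l^2\,\mathcal D_j\mathcal D_l\ln|x_j^m-x_l^m|
\end{gather*}
for some smooth functions $\mathcal U_j$. Moreover,
\begin{equation}\label{5-5}
\dot v=-\mathsf M^{-1}\nabla\mathcal V+(i\nu_jv_j)_{j=1}^N+O(\ep^2)\,v .
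\end{equation}
\end{lemma}
\begin{proof}
For $v=0$ the stream function is constant on each circle, while the part of $\mu_j$ which is linear in $v$ has mass zero. So $E$ has no term linear in $v$.

By \eqref{2-1}, the uniform part of $\mu_0$ generates, outside its circle, the stream function
\[
\psi_*=2\pi G_\lambda(\cdot,0)=-\ln|z|+\ep^2\psi_1+o(\ep^2).
\]
Let $w$ be its complex velocity. Then $f_j=w+O(\ep^2)$ for $j\ne0$. Also $f_0=O(\ep^2)$, and $f_{0,0}=0$ by symmetry. By \eqref{5-2}, the nonuniform part of $\mu_0$ contributes $O(\ep^6)$ to $E$.

Let $j\ne0$. From \eqref{5-2} and the series $-\ln|e^{i\theta}-e^{i\alpha}|=\sum_{n\ge1}n^{-1}\cos n(\theta-\alpha)$ we obtain
\begin{align*}
\int\psi_*\,d\mu_j+S(\mu_j)=\text{const}&+2\pi\rho_j^2\Big(\nu_j\psi_*-\frac{|w|^2}2+\frac{|P_j+\bar w|^2}2\Big)\\
&-\frac\pi2\rho_j^4|w'|^2+O(\ep^6),
\end{align*}
with $\psi_*,w,w'$ evaluated at $x_j$. Here $P_j+\bar w=v_j+O(\ep^2)$, $|w'|=|x_j|^{-2}+o(1)$, and
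\[
\nu_j\psi_*-\tfrac12|w|^2=V_j+\ep^2\mathcal D_j\psi_1+o(\ep^2).
\]

For harmonic $\phi$, \eqref{5-2} also gives
\[
\int\phi\,d\mu_j=2\pi\rho_j^2\big(\nu_j\phi+(iP_j)\cdot\nabla\phi\big)(x_j)+O(\ep^4).
\]
For $v=0$ we have $iP_j=x_j/|x_j|^2+O(\ep^2)$, so the main term is $2\pi\rho_j^2\mathcal D_j\phi$. Hence the interactions among the noncentral discs are $O(\ep^4)$, and their part involving $H_\lambda$ is $o(\ep^4)$. The interaction of a disc with its own copies depends, at this order and for $v=0$, only on $|x_j|$. Summing the remaining logarithmic interactions over the rotated copies gives the stated expansions.

By \eqref{5-2}, the second equation in \eqref{5-3} is
\[
\dot P_j=i\nu_jP_j-\overline{f_{j,1}P_j}+O(\ep^2).
\]
Substituting $P_j=v_j-\overline{w(x_j)}+O(\ep^2)$, the terms $\overline{w'v_j}$ cancel, and
\[
\dot v_j=i\nu_jv_j-i\nu_j\bar w+w\overline{w'}+O(\ep^2).
\]
Thus $\dot v=\mathsf a(x)+(i\nu_jv_j)_j+O(\ep^2)v$, where $\mathsf a(x)$ is the value of $\dot v$ at $v=0$. The energy is conserved, by Proposition \ref{p5-1}. The terms of $\dot E=0$ which are linear in $v$ give $\mathsf M\mathsf a=-\nabla\mathcal V$.
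\end{proof}

We now define the \emph{bead system}. It is specified by distinct heights $y_j\in\R$, weights $q_j>0$ and open intervals $I_j$ of length less than $2\pi$. Its variables are $\xi_j\in I_j$, and we write $\zeta_j=\xi_j+iy_j$. It is the mechanical system with masses
\[
M_j=\frac{q_je^{-4y_j/m}}{2m^2}
\]
and potential
\begin{equation}\label{5-6}
\begin{gathered}
\mathcal W=\sum_{1\le j<l\le N}q_jq_l\,\mathcal K(\zeta_j-\zeta_l)+\sum_{j=1}^Nq_j\Re e^{i\ell\zeta_j},\\
\mathcal K(\zeta)=\Re\frac{m^2}{4\sin^2(\zeta/2)}-\ln|\sin(\zeta/2)| .
\end{gathered}
\end{equation}

\begin{proposition}\label{p5-3}
Every bead system is realizable.
\end{proposition}
\begin{proof}
Take $R_j=e^{-y_j/m}$ and $a_j^2=q_j/\nu_j$. Let $B_j$ be a thin annular sector around the arc $\{R_je^{i\xi/m}:\xi\in I_j\}$. On these arcs $x_j^m=e^{i\zeta_j}$ and $a_j^2\mathcal D_j=q_j(1+x_j\cdot\nabla_{x_j})$. The identity
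\[
(1+z\partial_z)(1+z'\partial_{z'})\log(z^m-z'^m)=\log(z^m-z'^m)+m+\frac{m^2z^mz'^m}{(z^m-z'^m)^2}
\]
shows that $\mathcal U=\mathcal W+\text{const}$ there.

We have $V_j'(R_j)=0$ and $V_j''(R_j)=-2\nu_j^2$. Dropping the index $j$, set
\[
x=(R+\ep n)e^{i\xi/m},\qquad v=\ep(\beta+i\alpha)e^{i\xi/m},
\]
and introduce
\[
A=\alpha-\nu n+\frac\ep R\Big(n\alpha-\frac{\nu n^2}2\Big),\qquad B=\nu n-A .
\]
Then $\ep RA=x\times v-\frac\nu2(|x|^2-R^2)$. Neither a radial force nor the term $i\nu v$ contributes to the derivative of this quantity. Since $v$ and $V_j'(|x_j|)$ are $O(\ep)$, equation \eqref{5-5} becomes
\begin{align*}
\dot\xi&=\ep\Big(\frac mR(2A+B)+o(1)\Big),&\dot A&=\ep\Big(-\frac m{a^2R}\partial_\xi\mathcal W+o(1)\Big),\\
\dot B&=\nu\beta+o(1),&\dot\beta&=\nu B+o(1).
\end{align*}
Furthermore,
\[
\frac{E-\text{const}}{2\pi m\ep^4}\longrightarrow\sum_{j=1}^Na_j^2\Big(\frac{(2A_j+B_j)^2+\beta_j^2}2-(A_j+B_j)^2\Big)+\mathcal W .
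\]
The fast variables $(B_j,\beta_j)$ have eigenvalues $\pm\nu_j$. Apply Lemma \ref{l2-2} in the time $\ep t$. At $B=\beta=0$ the limit is $M_j\ddot\xi_j=-\partial_{\xi_j}\mathcal W$ with $M_j=a_j^2R_j^2/(2m^2)$, and $a_j^2A_j^2=\frac12M_j\dot\xi_j^2$. This is the bead system.
\end{proof}

\section{Construction of potentials}\label{s6}
From now on the argument is finite-dimensional. For $\Im\zeta>0$,
\[
\mathcal K(\zeta)=-\sum_{n\ge1}(m^2n-n^{-1})\Re e^{in\zeta}+\text{a function of }\Im\zeta .
\]
Suppose that a bead of weight $q$ is added above a given configuration. Up to a constant, its potential energy is $q\Re\sum_{n\ge1}\beta_ne^{in\zeta}$, where
\begin{equation}\label{6-1}
\beta_n=\delta_{n\ell}-(m^2n-n^{-1})\sum_jq_je^{-in\zeta_j}.
\end{equation}
The next lemma prescribes finitely many of these coefficients by means of a hyperbolic equilibrium.

\begin{lemma}\label{l6-1}
Let $K\ge\ell$. There are heights $y_0<\dots<y_J$ and a compact family of weights $q_j>0$ and positions $\xi_j^*$ with the following properties. For each member, $\xi^*$ is a critical point of $\mathcal W$ with negative definite Hessian. Every vector of norm at most $1/2$ in $\C^K$ equals $(\beta_1,\dots,\beta_K)$ for some member.
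\end{lemma}
\begin{proof}
Put $z_*=\sqrt3+i$ and $\varphi(s)=\Re(z_*+s)^{-2}$. Since $z_*^3=8i$, we have
\[
\varphi'(0)=0,\qquad\varphi''(0)=-\tfrac3{16}.
\]
Fix $0<c\le1/\ell$ such that $\varphi''\le-1/8$ on $[-c,c]$.

\emph{Step 1: a density.} For $d$ in the closed unit ball of $\C^K$ we construct a Lipschitz function $\sigma_d\ge1$ on a fixed interval $[0,Y]$, affine in $d$, such that
\begin{equation}\label{6-2}
\begin{gathered}
\int_0^Y\sigma_d\,e^{i\ell z_*y}dy=1,\\
\delta_{n\ell}-(m^2n-n^{-1})\int_0^Y\sigma_d\,e^{-inz_*y}dy=d_n\qquad(1\le n\le K).
\end{gathered}
\end{equation}
The $K+1$ exponents $i\ell z_*$, $-inz_*$ and their conjugates are distinct and not real. For each such exponent $a$, the function $e^{-y\Re a}\mathbf 1_{[0,2\pi/|\Im a|]}$ has zero integral against $e^{ay}$. Let $\sigma_*$ be the convolution of these $K+1$ functions. It is Lipschitz, it is positive in the interior of its support $[0,Y]$, and it annihilates all the exponentials in \eqref{6-2}.

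By linear independence there is a real smooth function $\chi_d$, supported in $[Y/3,2Y/3]$ and affine in $d$, such that $1+\chi_d$ satisfies \eqref{6-2}. Take $\sigma_d=1+\chi_d+C\sigma_*$ with $C$ large.

\emph{Step 2: a chain.} Let $\Delta=Y/J$, $y_j=j\Delta$ and $q_j=\Delta\sigma_d(y_j)$. We use coordinates $(T,s)\in\R\times\R^J$ defined by
\[
\xi_j=\sqrt3\,y_j+T+\Delta(s_1+\dots+s_j),
\]
and work in the Euclidean ball $T^2+|s|^2\le c^2$. For $j<l$,
\[
\zeta_l-\zeta_j=(l-j)\Delta\,(z_*+s_{jl}),
\]
where $s_{jl}$ is the average of $s_{j+1},\dots,s_l$. All estimates below are uniform in $d$ and $J$.

Write $\mathcal K=m^2\Re\zeta^{-2}+\mathcal K_1$. On the set $\{y(z_*+t):0<y\le Y,\ |t|\le1\}$ we have $|\partial_\xi^n\mathcal K_1|\le Cy^{-n}$ for $n=1,2$. The first part of $\mathcal K$ contributes
\[
m^2\sum_{j<l}\frac{\sigma_d(y_j)\sigma_d(y_l)}{(l-j)^2}\,\varphi(s_{jl})
\]
to $\mathcal W$. Its gradient vanishes at $s=0$. Every summand is concave, and the terms with $l=j+1$ show that its Hessian in $s$ is at most $-\frac{m^2}8I$.

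Each summand coming from $\mathcal K_1$ has first and second derivatives $O(\Delta^2)$ with respect to $s_{jl}$. For every $s\in\R^J$, the inequalities of Jensen and Cauchy--Schwarz give
\[
\sum_{j<l}s_{jl}^2\le J|s|^2,\qquad\sum_{j<l}|s_{jl}|\le J^{3/2}|s| .
\]
So this part of $\mathcal W$ has gradient $O(\Delta^{1/2})$ and Hessian $O(\Delta)$.

Finally, the linear forms $\Delta(s_1+\dots+s_j)$ have norm $O(\Delta^{1/2})$. By \eqref{6-2}, the last sum in \eqref{5-6} is $\cos\ell T+O(\Delta^{1/2})$ in $C^2$.

For large $J$, the function $\mathcal W$ is therefore uniformly concave on the ball, and its gradient at the center is $O(\Delta^{1/2})$. It has a unique maximum $\xi^*$, which is interior, nondegenerate and continuous in $d$. At this point $\zeta_j=z_*y_j+O(\Delta^{1/2})$. By \eqref{6-1} and \eqref{6-2},
\[
(\beta_1,\dots,\beta_K)=d+O(\Delta^{1/2}).
\]
Fix $J$ so that the error is at most $1/2$. Brouwer's fixed point theorem gives the last assertion.
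\end{proof}

\begin{proposition}\label{p6-2}
For every complex polynomial $Q$, a bead system remains realizable when its potential is replaced by
\[
\mathcal W_Q=\sum_{j<l}q_jq_l\,\mathcal K(\zeta_j-\zeta_l)+\sum_jq_j\Re Q(e^{i\zeta_j}).
\]
\end{proposition}
\begin{proof}
We may assume that $Q(z)=\sum_{n=1}^Kc_nz^n$ with $K\ge\max(\ell,2)$. Let $\Lambda\to\infty$ and put $\vartheta=e^{-(K+1/2)\Lambda}$. By Lemma \ref{l6-1} there is a chain with
\[
\beta_n=\vartheta e^{n\Lambda}c_n\qquad(1\le n\le K),
\]
since these numbers tend to zero. Along a sequence, its weights, positions and Hessians converge. Let $\mathsf H<0$ be the limiting Hessian.

Add the given beads to the chain, with heights $y_j+\Lambda$ and weights $\vartheta q_j$. The combined system is realizable by Proposition \ref{p5-3}. Write the positions of the chain as $\xi^*+\vartheta u$, and those of the added beads as $\xi$. Its potential satisfies
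\[
\vartheta^{-2}(\mathcal W-\text{const})\longrightarrow\tfrac12\langle\mathsf Hu,u\rangle+\mathcal W_Q(\xi)\qquad\text{in }C^\infty_{loc}.
\]
Indeed, the $j$th added bead has energy $\vartheta q_j\Re\sum_n\beta_ne^{-n\Lambda}e^{in\zeta_j}$ in the field \eqref{6-1}. At $u=0$, the terms with $n\le K$ give $\vartheta^2q_j\Re Q(e^{i\zeta_j})$. Since $|\beta_n|\le Cne^{nY}$, the other terms are $O(\vartheta^2e^{-\Lambda/2})$. The change caused by $u$ is $O(\vartheta^2e^{-\Lambda})$.

The added beads have masses $\vartheta e^{-4\Lambda/m}M_j$. Put $\mu^2=\vartheta e^{4\Lambda/m}$, which tends to zero because $K\ge2$. If $\mathsf M_c$ is the limiting mass matrix of the chain, the equations are
\[
\mathsf M_c\ddot u=-\mathsf Hu+o(1),\qquad M_j\ddot\xi_j=\mu^2\big(-\partial_{\xi_j}\mathcal W_Q+o(1)\big).
\]
The first is hyperbolic since $\mathsf H<0$. After division by $\vartheta^2$, the kinetic energy is $\frac12\langle\mathsf M_c\dot u,\dot u\rangle+\frac12\sum_jM_j(\dot\xi_j/\mu)^2+o(1)$. Apply Lemma \ref{l2-2} with slow variables $(\xi,\dot\xi/\mu)$ and fast variables $(u,\dot u)$.
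\end{proof}

\begin{proposition}\label{p6-3}
Let $z_1,\dots,z_N\in\C$ be distinct, let $d_j>0$, and let $F_j$ be real polynomials of one variable. The mechanical system on Euclidean $\R^N$ with potential
\begin{equation}\label{6-3}
\sum_{j<l}C_{jl}u_ju_l+\sum_jF_j(u_j),\qquad C_{jl}=d_jd_l\Re(z_j-z_l)^{-4},
\end{equation}
is realizable.
\end{proposition}
\begin{proof}
Fix points $\zeta_j^0=\xi_j^0+iy_j$ with distinct heights. Apply Runge's theorem on small disjoint closed discs around the points $e^{i\zeta_j^0}$. It shows that, on fixed small intervals around the $\xi_j^0$, the functions $q_j\Re Q(e^{i\zeta_j})$ can approximate any given real polynomials in $\xi_j$, with all derivatives. By Lemma \ref{l2-2}, we may replace the last sum in $\mathcal W_Q$ by an arbitrary sum of such polynomials.

Put $\xi_j=\xi_j^0+tM_j^{-1/2}u_j$. Choose the polynomials so that they cancel the linear and diagonal quadratic Taylor terms of the pair interaction at $\xi^0$, and add $t^2F_j(u_j)$. Subtract a constant from the energy, divide by $t^2$ and let $t\to0$. We obtain unit masses and a potential of the form \eqref{6-3}, with $C_{jl}$ replaced by
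\[
-\frac{q_jq_l}{\sqrt{M_jM_l}}\,\partial_\xi^2\mathcal K(\zeta_j^0-\zeta_l^0).
\]
The numbers $q_j/\sqrt{M_j}$ can be given any positive values. Take $\zeta_j^0=\tau e^{i\pi/4}z_j$ and $q_j/\sqrt{M_j}=\tau^2d_j/(\sqrt6\,m)$. Since $\partial_\xi^2\mathcal K=6m^2\Re\zeta^{-4}+O(|\zeta|^{-2})$, these coefficients tend to $C_{jl}$ as $\tau\to0$. The heights are distinct for a dense set of $(z_j)$, and one more limit gives the general case.
\end{proof}

\begin{lemma}\label{l6-4}
Given $n\ge1$ and $D\ge2$, there are $z_j,d_j$ as above and real numbers $C_{jj}$ such that the form $\mathcal Q(u)=\sum_{j,l}C_{jl}u_ju_l$ has the following properties. It is nonpositive, its kernel has dimension $n$, and every polynomial of degree at most $D$ on the kernel is the restriction of a sum $\sum_jF_j(u_j)$ of polynomials.
\end{lemma}
\begin{proof}
Call a finite family of linear forms on $\R^n$ \emph{rich} if, for each $d\le D$, their $d$th powers span the homogeneous polynomials of degree $d$. Rich families exist by polarization, and richness is an open condition. Using one, identify $\R^n$ with a subspace $E_0\subset\R^A$ on which the coordinates $U_1,\dots,U_A$ form a rich family. Let $\mathsf C$ be minus the orthogonal projection onto $E_0^\perp$.

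\emph{Step 1: stability of the kernel.} A symmetric matrix near $\mathsf C$ is negative definite on $E_0^\perp$. It is nonpositive with an $n$-dimensional kernel exactly when its Schur complement on $E_0$ vanishes, and the kernel is then close to $E_0$.

For $\mathsf C+\diag(b)$, $b\in\R^A$, the Schur complement vanishes at $b=0$. Its derivative there is $b\mapsto\sum_ab_aU_a^2|_{E_0}$, which is onto by richness. By the inverse function theorem, any family $\mathsf S(b)$ sufficiently $C^1$-close to $\mathsf C+\diag(b)$ on $|b|\le1$ has a nonpositive member with an $n$-dimensional kernel close to $E_0$.

\emph{Step 2: densities on parallel lines.} We construct positive smooth functions $\sigma_a$ on compact intervals $I_a$, $1\le a\le A$, such that for $a\ne a'$ the number
\begin{equation}\label{6-4}
\int_{I_a}\int_{I_{a'}}\sigma_a(t)\sigma_{a'}(t')\Re\big(t-t'+i(a-a')\big)^{-4}\,dt'\,dt
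\end{equation}
is as close as we like to $\mathsf C_{aa'}$.

We first ignore positivity. For each pair $a<a'$ choose a point $t_{aa'}$, with these points far apart. At $t_{aa'}$, give $\sigma_a$ a narrow bump of integral $1$, and $\sigma_{a'}$ one of integral $(a-a')^4\mathsf C_{aa'}$. This gives the required approximation.

Now take $I_a=[-aR,aR]$ and add to every $\sigma_a$ a fixed constant which makes it positive. Integrating the kernel explicitly, the new terms in \eqref{6-4} involving a bump are $O(R^{-3})$. The term involving two constants is $O(R^{-2})$, because the endpoints of $I_a$ and $I_{a'}$ are at least $R$ apart. It suffices to take $R$ large.

\emph{Step 3: discretization.} Let the $z_j$ be the points $t+ia$ with $t\in I_a\cap\Delta\mathbb Z$, and put $d_j=\Delta\sigma_a(t)$. Write $\langle\cdot\rangle_a$ for the average over the $a$th line. Choose the diagonal coefficients so that
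\[
\mathcal Q(u)=-\sum_{\substack{j<l\\\text{same line}}}C_{jl}(u_j-u_l)^2+\sum_{\substack{j,l\\\text{different lines}}}C_{jl}u_ju_l+\sum_a(\mathsf C_{aa}+b_a)\langle u^2\rangle_a .
\]
On the $a$th line write $u_j=U_a+v_j$ with $\langle v\rangle_a=0$, and put $\|u\|^2=\sum_a\langle u^2\rangle_a$.

On each line $C_{jl}>0$, and $C_{jl}\ge c\Delta^{-2}$ for neighbors. By the discrete Poincar\'e inequality, the first term of $\mathcal Q$ is at most $-c'\Delta^{-1}\|v\|^2$. The other two terms form a quadratic form which is bounded for $\|\cdot\|$, uniformly in $\Delta$. At $v=0$ its off-diagonal entries are Riemann sums for \eqref{6-4}.

For small $\Delta$ it follows that $\mathcal Q$ has a unique maximum in $v$ for given $U$. The maximizer $v(U)$ is linear in $U$, with $\|v(U)\|\le C\Delta|U|$. The maximum value is a quadratic form $\mathsf S(b)$ in $U$. It differs from $\mathcal Q|_{v=0}$ by $O(\Delta)$, together with its derivatives in $b$.

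Thus $\mathsf S(b)$ can be made arbitrarily $C^1$-close to $\mathsf C+\diag(b)$. Choose $b$ by Step 1. Then $\mathcal Q\le0$ and
\[
\ker\mathcal Q=\{U+v(U):U\in\ker\mathsf S(b)\}.
\]
Moreover $\max_j|v_j(U)|\le C\Delta^{1/2}|U|$. Selecting one coordinate $u_j$ from each line therefore gives a family of forms on the kernel which is close to the original rich family. Hence it is rich.
\end{proof}

\section{Existence of invariant manifolds}\label{s7}
The last ingredient is a constraining potential, as in \cite{RU}. We give it the sign opposite to the usual one, which makes the constraint normally hyperbolic.

\begin{lemma}\label{l7-1}
Let $M\subset\R^n$ be a submanifold, and let $W,V$ be smooth near $M$. Suppose that $W$ and $\nabla W$ vanish on $M$, and that the Hessian of $W$ is negative definite on the normal spaces. If the Euclidean systems with potentials $\mu^{-2}W+V$ are realizable near $M$ for all small $\mu>0$, then $(M,V|_M)$ with the induced metric is realizable.
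\end{lemma}
\begin{proof}
Write $x=q+\mu y$ and $\dot x=p+y'$, with $q\in M$, $p\in T_qM$, and $y,y'$ normal at $q$. Put $B=-\nabla^2W(q)$. This symmetric map vanishes on $T_qM$ and is positive on the normal space. The force is
\[
\mu^{-1}By-\nabla V(q)-\tfrac12\nabla^3W(q)[y,y]+O(\mu).
\]
Separating tangential and normal components, and using covariant derivatives, we get
\begin{align*}
\dot q&=p+O(\mu),&\nabla_tp&=-\nabla_MV+\mathcal R(q,p,y,y')+O(\mu),\\
\mu\nabla_ty&=y',&\mu\nabla_ty'&=By+O(\mu).
\end{align*}
Here $\mathcal R$ is smooth and vanishes for $y=y'=0$. The energy is
\[
\tfrac12\big(|p|^2+|y'|^2-\langle By,y\rangle\big)+V(q)+O(\mu).
\]
All remainders are smooth in $\mu$ and in the variables. The eigenvalues of the fast system are those of $\pm B^{1/2}$, so Lemma \ref{l2-2} applies over $P=TM$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}.} Let $\Omega$ be a bounded domain. We must show that every mechanical system is realizable.

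First let $V$ be a polynomial on Euclidean $\R^n$. Take $\mathcal Q$ from Lemma \ref{l6-4} and identify $\R^n$ isometrically with its kernel. Choose the $F_j$ so that $\sum_jF_j(u_j)=V$ on the kernel. The potential $\frac12\mu^{-2}\mathcal Q+\sum_jF_j$ has the form \eqref{6-3}, with $d_j$ replaced by $d_j/\mu$. By Proposition \ref{p6-3} and Lemma \ref{l7-1}, $(\R^n,V)$ is realizable. Polynomial approximation and Lemma \ref{l2-2} extend this to every smooth potential on an open subset of $\R^n$.

For a general system only a relatively compact part of $M$ matters. By doubling a compact domain, we may assume that $M$ is closed. By Nash's theorem \cite{Nash}, $M$ embeds smoothly and isometrically in some $\R^n$. Extend $V$ to a tubular neighborhood and apply Lemma \ref{l7-1} with $W=-\frac12\operatorname{dist}(\cdot,M)^2$.

For $\T^2$, apply the result to the square $(0,\pi)^2$, with its center as origin and $m=4$. Extend $\psi$ by odd reflection across the sides. The extended vorticity vanishes near the sides, so the vorticity equation holds on all of $\T^2$. The mean velocity is zero. The extension is therefore a weak solution, and its energy is four times the original one. \qed

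\medskip
\noindent{\bf Proof of Corollary \ref{cor}.} Let $M$ be closed, and apply Theorem \ref{thm1} with $V=0$ and $O=\{|\dot q|<2\}$. For small $\delta$, the set
\[
\Sigma=\{c_1\,\mathcal E\circ\Phi+c_2=\tfrac12\}
\]
is a compact hypersurface $C^r$-close to the unit tangent bundle $SM$. By conservation of energy it is invariant under $Y$, so the corresponding Euler solutions are global. After identifying $\Sigma$ with $SM$, the field $Y$ is $C^1$-close to the geodesic field.

In negative curvature the geodesic flow is Anosov and structurally stable \cite[Sections 17.6 and 18.2]{KH}. This proves (i).

For (ii), let $f$ be the diffeomorphism and $M$ its mapping torus, with angle $\theta$ and suspension field $Z$. Choose a metric for which $Z$ has length one and is orthogonal to the fibers. Then $Z=\nabla\theta$ and $|\nabla\theta|=1$, so the orbits of $Z$ are geodesics. The graph of $Z$ is thus an invariant submanifold of $SM$ carrying the suspension flow.

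The linearized geodesic flow preserves the contact hyperplanes of $SM$ and their symplectic form. The contact form restricts to $d\theta$ on the graph of $Z$. Hence $\ker d\theta$ defines an invariant Lagrangian subbundle of these hyperplanes. On this subbundle the linearized flow is the suspension of $df$, and on the quotient it is the dual cocycle. Over the suspended hyperbolic set, both are hyperbolic.

A block triangular cocycle over a compact set with hyperbolic diagonal blocks is hyperbolic, since rescaling one block makes the off-diagonal part small. The suspended set is therefore a hyperbolic set of the geodesic flow. Hyperbolic sets persist up to orbit equivalence under $C^1$-small perturbations \cite[Section 18.2]{KH}. Applying this to $Y|_\Sigma$ proves (ii). \qed

\end{document}
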